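# Kollár's conjecture on the holomorphic Euler characteristic in dimension at most four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective $n$-fold with generically large fundamental group. We prove that its universal cover carries no nonzero $L^2$ holomorphic $p$-form for $p\le\min(3,n-1)$. It follows that $\chi(X,K_X)\ge0$ when $n\le4$, as conjectured by Kollár. No linearity or residual finiteness is assumed.

## 1. Introduction

A smooth complex projective variety $X$ has *generically large fundamental group* if $\pi_1(Z^{\rm norm})$ has infinite image in $\pi_1(X)$ for every positive-dimensional irreducible subvariety $Z$ through a very general point.

**Conjecture** (Kollár [Ko, 18.12.1]). For such $X$ one has $\chi(X,K_X)\ge0$.

The conjecture is classical in dimension at most two. It is also known in the following cases:

- threefolds with a Gorenstein minimal model, by Miyaoka's inequality [Mi];
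- varieties of maximal Albanese dimension (Green–Lazarsfeld [GL]);
- Kähler hyperbolic manifolds and their generalizations (Gromov [G2], Cao–Xavier [CX], Jost–Zuo [JZ]);
- varieties with a generically large *linear* representation (Deng–Wang [DW]).

Write $\mathcal H^p(M)$ for the space of $L^2$ holomorphic $p$-forms on a cover $M$ of $X$. Under their linearity hypothesis, Deng and Wang prove $\mathcal H^p(\widetilde X)=0$ for all $p<\dim X$. For arbitrary groups this vanishing was, to my knowledge, known only for $p\le1$ (Gromov [G1]).

All covers below are connected and Galois. Call a cover *generically large* if the union of its positive-dimensional compact irreducible analytic subsets has measure zero. Under Kollár's hypothesis, the universal cover has this property.

**Theorem A.** Let $M\to X$ be a generically large cover of a smooth projective $n$-fold, and let $p<n$. Then $\mathcal H^p(M)=0$ if $p\le2$, and also if $p=3$ and $M$ is simply connected.

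**Corollary B.** If $X$ has generically large fundamental group and $n\le4$, then
$$\chi(X,K_X)=\dim_{\pi_1(X)}\mathcal H^n(\widetilde X)\ge0 .$$
In particular, every aspherical projective fourfold satisfies $\chi(\mathcal O_X)\ge0$.

The corollary follows from Serre duality and Atiyah's formula $\chi(\mathcal O_X)=\sum_p(-1)^p\dim_{\pi_1(X)}\mathcal H^p(\widetilde X)$ [At]. We do not settle the conjecture for $n\ge5$.

**Method.** The starting point is the total positivity argument of Bei [Be]. There, $i\partial\bar\partial\log|s|^2$ is integrated against a Gauduchon form, so that only a total curvature matters. We use this on an infinite cover, replacing the Gauduchon form by
$$S_\alpha=i^{p^2}\alpha\wedge\bar\alpha\wedge\omega^{n-p-1},\qquad \alpha\in\mathcal H^p(M).$$
This form, which also appears in [JZ, DW], is closed and positive and has *finite mass*. Hence almost plurisubharmonic functions are almost constant in the directions of $S_\alpha$.

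We construct such functions from sections of an ample bundle (§4). A Čech argument turns them into a Hilbert-valued holomorphic form (§5). That form yields a fibration (§6), and we conclude by induction on $p$.

## 2. Total positivity on a cover

Fix a Kähler form $\omega$ on $X$ and pull it back to all covers. For a cover $M$ with group $\Gamma$, fix connected open sets $D\Subset D'\Subset M$ and a function $0\le\rho\in C_c^\infty(D)$ with $\sum_\gamma\gamma_*\rho=1$. We call the sets $\gamma D$ *cells*.

The Laplacian $\Box$ is real and commutes with $\partial$ and $\bar\partial$. In particular, $L^2$ holomorphic forms are closed. Let $\Pi_\eta$ be the spectral projection of $\Box$ onto $[0,\eta]$. Elliptic estimates give
$$\sum_\gamma\|h\|^2_{C^m(\gamma D')}\le C_m\|h\|^2\qquad\text{if }h=\Pi_1h. \tag{2.1}$$

**Lemma 2.1.** Let $h=\Pi_\eta h$ be an $L^2$ form of type $(j,0)$, with $j<n$ and $0\le\eta\le1$.

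(a) If $\psi\le0$ is smooth and $i\partial\bar\partial\psi\ge-\varepsilon\omega$, then $\int e^\psi|\partial\psi\wedge h|^2\le C(\varepsilon+\eta)\|h\|^2$.

(b) If $\eta=0$ and $g$ is a real pluriharmonic function with bounded differential, then $\partial g\wedge h=0$.

*Proof.* The forms $S_h$ and $dS_h$ are integrable, and $\|\partial\bar\partial S_h\|_{L^1}\le C\eta\|h\|^2$. Finite sums of translates of $\rho$ give cutoffs $\chi_k\uparrow1$ with uniformly bounded derivatives. For bounded smooth $v$, Stokes' formula gives
$$\lim_k\int\chi_k\, i\partial\bar\partial v\wedge S_h=\int v\,i\partial\bar\partial S_h .$$
For a $(1,0)$-form $\xi$, the form $i\xi\wedge\bar\xi\wedge S_h$ is a positive constant times $|\xi\wedge h|^2\omega^n$.

For (a), take $v=e^\psi$ and use $i\partial\bar\partial v\ge e^\psi i\partial\psi\wedge\bar\partial\psi-\varepsilon\omega$. For (b), take $v=-t^2\cos(g/t)$. Then $\int\cos(g/t)\,|\partial g\wedge h|^2=0$, and we let $t\to\infty$. ∎

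**Standing notation.** Suppose that $\mathcal H=\mathcal H^p(M)\ne0$, with $1\le p<n$. The subsheaf $\mathcal E\subset\Omega^p_M$ generated by $\mathcal H$ is coherent and $\Gamma$-invariant, so it descends to $X$. Put
$$\mathcal C=\{\xi\in\Omega^1_X:\xi\wedge\mathcal E=0\},\qquad q=\operatorname{rank}\mathcal C\le p .$$
On a dense Zariski open set $X^\circ$, both sheaves are subbundles and $\mathcal C$ is the pointwise annihilator of $\mathcal E$. Let $\mathcal F\subset T_{X^\circ}$ be the common kernel of $\mathcal C$. It has rank $n-q>0$.

Let $N$ be a cover of $X$ dominated by $M$. Let $\psi\le0$ be smooth on $N$ with $i\partial\bar\partial\psi\ge-\varepsilon\omega$. Near any point over $X^\circ$, finitely many $\alpha_k\in\mathcal H$ satisfy $\sum|\xi\wedge\alpha_k|^2\ge c\operatorname{dist}(\xi,\mathcal C)^2$. Applying Lemma 2.1(a) on $M$, we obtain
$$e^{\psi/2}\operatorname{dist}(\partial\psi,\mathcal C)\to0\quad\text{locally in measure on }N\text{ as }\varepsilon\to0,\text{ uniformly in }\psi. \tag{2.2}$$

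## 3. Two reductions

The first is a variant of an argument of Gromov and Campana [G2, Ca].

**Lemma 3.1.** If $q=p$, then $M$ is not generically large.

*Proof.* In this case $\mathcal E$ has rank one. Let $K=\sum|\alpha_k|^2$ for an orthonormal basis of $\mathcal H$. This function is $\Gamma$-invariant. Locally, finitely many elements of $\mathcal H$ generate $\mathcal E$. Cartan's Theorem B and the open mapping theorem therefore give
$$|\alpha|^2\le C\|\alpha\|^2_{L^2(\gamma D')}K\quad\text{on }\gamma D\qquad(\alpha\in\mathcal H,\ \gamma\in\Gamma). \tag{3.1}$$

Fix $x$ over $X^\circ$. The forms vanishing at $x$ make up a hyperplane of $\mathcal H$. Let $Z_x$ be their common zero set, and let $\alpha_0$ be a unit vector orthogonal to them. On $Z_x$ we have $K=|\alpha_0|^2$. By (3.1), $Z_x\cap\{K>0\}$ is relatively compact. Hence every irreducible component of $Z_x$ through $x$ is compact.

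All forms in $\mathcal H$ are closed, so $d(\alpha/\alpha_0)\wedge\alpha_0=0$. Thus the ratios $\alpha/\alpha_0$ are constant along $\mathcal F$, and $\dim_xZ_x>0$. ∎

The second reduction is modelled on generic vanishing [GL].

**Lemma 3.2.** Suppose that $\Gamma$ surjects onto $\mathbb Z$. Then there are a cover $M'$ of $X$ dominating $M$, a nonzero $\alpha\in\mathcal H^p(M')$, and a nonconstant rational function $f$ on $X$ with $df\wedge\alpha=0$.

*Proof.* Let $U(M)=\operatorname{Hom}(\Gamma,\mathbb R)$, a nonzero rational subspace of $H^1(X,\mathbb R)$. Choose a basis of harmonic forms $dh_1,\dots,dh_m$ whose periods give a surjection $\Gamma\to\mathbb Z^m$. Here $h=(h_1,\dots,h_m)$ is pluriharmonic on $M$.

Let $M'$ be the smallest cover of $M$ on which the conjugate $h^*$ is single-valued. It is Galois over $X$. The group $A=\operatorname{Gal}(M'/M)$ is central and finitely generated, and the periods of $h^*$ embed it in $\mathbb R^m$. We claim that $\mathcal H^p(M')\neq0$.

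For a unitary character $\chi$ of $A$, let $\mathcal H_\chi$ be the space of holomorphic $p$-forms on $M'$ that transform by $\chi$ and are $L^2$ over $M$. Let $b(\chi)$ be the integral over $X$ of its Bergman density. This density is a finite sum of squared norms of evaluation functionals. By Montel's theorem and Fatou's lemma, $b$ is therefore bounded and upper semicontinuous. For $s\in\mathbb R^m$, multiplication by $e^{-s\cdot(h+ih^*)}$ identifies the holomorphic $p$-forms in $L^2(M,e^{-2s\cdot h})$ with $\mathcal H_{\chi_s}$, where $\chi_s(a)=e^{-is\cdot a}$.

Now equip $\mathcal H$ with the weight $e^{-2\varphi}$, where
$$\varphi=\frac{Tk}{2\pi}\sum_{l}\sin\frac{2\pi h_l}{k}\qquad(T>0,\ k\in\mathbb N).$$
This weight is bounded and invariant under a subgroup $\Gamma_k$ of index $k^m$, so it does not change the von Neumann $\Gamma_k$-dimension. Thus the weighted Bergman density has average mass $b(1)$ over the $k^m$ fundamental domains in $M/\Gamma_k$. The density is bounded independently of $k$, since $\varphi$ is uniformly Lipschitz.

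Fix $y\in[0,1)^m$ and translate by an element with period $\lfloor ky\rfloor$. As $k\to\infty$, the translate of $\varphi$ converges, up to constants, to $s(y)\cdot h$, where $s_l(y)=T\cos2\pi y_l$. Montel's theorem and Fatou's lemma give
$$\int_{[0,1)^m}b(\chi_{s(y)})\,dy\ge b(1)>0 .$$
As $T\to\infty$, the law of $\chi_{s(y)}$ tends to Haar measure on $\widehat A$, by the Riemann–Lebesgue lemma. Upper semicontinuity gives $\int_{\widehat A}b>0$. Since $\mathcal H^p(M')=\int^\oplus\mathcal H_\chi\,d\chi$, the claim follows.

The space $U(M')$ contains $U(M)+JU(M)$. After finitely many repetitions we may therefore assume that $U(M')$ is a nonzero rational Hodge substructure. It defines a nonconstant morphism from $X$ to an abelian variety. By Lemma 2.1(b), the holomorphic $1$-forms pulled back from this abelian variety have zero wedge product with $\mathcal H^p(M')$. Take for $f$ the pullback of a nonconstant rational function on the image. ∎

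## 4. Almost plurisubharmonic wells

In §§4–6, $N\to X$ is an infinite cover with group $\Lambda$, dominated by $M$. The data $D,D',\rho$ now refer to $N$. Constants $C,c>0$ may change from line to line.

The $\omega$-plurisubharmonic functions $v\le0$ on $N$ with $\sup_Dv\ge-1$ form a relatively compact family in $L^1_{\rm loc}$. By [Hö, Theorem 4.4.5], they satisfy
$$\int_De^{-cv}\le C. \tag{4.1}$$

**Lemma 4.1.** After multiplying $\omega$ by a constant, there are arbitrarily small $\varepsilon>0$ and smooth functions $\psi\le0$ on $N$ with $i\partial\bar\partial\psi\ge-\varepsilon\omega$ such that the following holds. Put
$$A(\tau)=\{\gamma:\sup_{\gamma D}\psi\le-\tau\},\qquad V=|A(1)|,\qquad \zeta_\tau=\sum_{\gamma\in A(\tau)}\gamma_*\rho .$$
Then $1\le V<\infty$, and for $\varepsilon\le\tau\le1$:

(a) $|A(\tau)|\le\tau^{-n-1}V$.

(b) For $b>0$, the set $\{\psi\le-b\}\cap\operatorname{supp}(1-\zeta_\tau)$ meets each cell in measure at most $Ce^{-cb/\tau}$.

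*Proof.* By Hörmander's estimates, the pullback of a sufficiently ample Hermitian line bundle is generated by its $L^2$ holomorphic sections on $N$. Their Bergman density $B$ is smooth, positive and $\Lambda$-invariant. Let $B_m$ be the Bergman density of the subspace of sections vanishing to order at least $m$ at a fixed point of $D$. Then $\int_N(B-B_m)\le Cm^n$. After scaling $\omega$ independently of $m$, both
$$u_0=\log\frac{B_m}B\qquad\text{and}\qquad u=\log\Big(e^{-m}+(1-e^{-m})\frac{B_m}B\Big)$$
are nonpositive and $\omega$-plurisubharmonic, and $u$ is smooth.

Near the chosen point, $u_0\le2m\log|z|+O(1)$. Applying (4.1) to $u_0/(1+|\sup_Du_0|)$ gives $\sup_Du_0\le-cm$ for large $m$. Hence $\sup_Du\le-cm$.

Let $\nu(s)=\#\{\gamma:\sup_{\gamma D}u\le-s\}$. We have just shown that $\nu(cm)\ge1$. On a cell counted by $\nu(1)$ we have $B_m\le B/e$, so $\nu(1)\le Cm^n$.

Choose $s\ge1$ maximizing $s^{n+1}\nu(s)$. Then $s^{n+1}\ge cm$, so $s\to\infty$ with $m$. Set $\psi=u/s$ and $\varepsilon=1/s$. Maximality gives (a). For (b), note that $\operatorname{supp}(1-\zeta_\tau)$ is covered by the cells $\gamma D$ with $\gamma\notin A(\tau)$, and apply (4.1) to $\psi/\tau$ on each of them. ∎

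## 5. Transverse forms

A unitary representation of $\Lambda$ is *tempered* if it is weakly contained in the regular representation. Ultraproducts of multiples of the regular representation are tempered. So is the tensor product of a tempered representation with any unitary representation.

We use the following limit construction, in the spirit of Mok [Mo] and Korevaar–Schoen [KS]. Let $\beta_k$ be equivariant $(j,0)$-forms on $N$ with values in multiples of the regular representation. Suppose that they are uniformly bounded in every $C^m$ and that $d\beta_k\to0$ uniformly. Their pointwise ultralimit is then an equivariant closed holomorphic form with values in a tempered representation.

For example, suppose $h_k=\Pi_{\eta_k}h_k$ has type $(j,0)$, with $\|h_k\|=1$ and $\eta_k\to0$. By (2.1), the construction applies to $\beta_k=(\gamma_*h_k)_{\gamma\in\Lambda}$, and the limit is nonzero.

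**Definition.** A *transverse form* is a nonzero equivariant closed holomorphic $j$-form $\beta$ on $N$, with values in a tempered representation $\mathfrak H$, which at a general point equals $\xi\otimes b$ with $\xi\in\bigwedge^j\mathcal C$ and $b\in\mathfrak H$. Its *Gauss map* is $\Phi=[b]:N\dashrightarrow\mathbb P(\mathfrak H)$.

If $f$ is a ratio of two scalar components of $\beta$, then $df\wedge\xi=0$. Contracting with vectors in $\mathcal F$ shows that $\Phi$ is constant along $\mathcal F$.

**Proposition 5.1.** Suppose that $0$ is not in the spectrum of $\Box$ on $(0,j)$-forms on $N$ for any $j<q$. Then $N$ carries a transverse form.

The proof uses Whitney forms and the Čech–Dolbeault zigzag. Take $\psi$ from Lemma 4.1 and write $\psi_\gamma=\gamma_*\psi$. The parameter $\varepsilon$ is always chosen last, and $o(1)$ refers to $\varepsilon\to0$. Until Step 6, constants do not depend on $\varepsilon,\tau,\lambda,\eta$.

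### Step 1. Norms and chains

Put $r=2n/(n+1)<2$ and $[v]^2=\sum_\gamma\|v\|^2_{L^r(\gamma D)}$. Suppose $v$ vanishes outside a set that meets each cell in measure at most $\theta$. Hölder's inequality gives
$$[v]\le C\theta^{1/(2n)}\|v\| . \tag{5.1}$$

For a $(0,j)$-form $v$, let $Rv$ be its component orthogonal to the image of $\bar\partial$. Thus $Rv=v$ when $j=0$. The Sobolev inequality and duality give $\|(1+\Box)^{-1/2}v\|\le C[v]$. Since $\bar\partial^*Rv=0$ and $\bar\partial Rv=\bar\partial v$, it follows for $0<\eta\le1$ that
$$\|\Pi_1v\|\le C[v],\qquad \|(1-\Pi_\eta)Rv\|\le C\eta^{-1/2}[\bar\partial v]. \tag{5.2}$$
The spectral hypothesis gives
$$\|Rv\|\le C[\bar\partial v]\qquad(j<q), \tag{5.3}$$
$$v-Rv=\bar\partial g\ \text{ for some $g$ with }\|g\|\le C\|v\|\qquad(1\le j\le q). \tag{5.4}$$

An *$l$-chain* is a family $a=(a_I)$ of forms, indexed by $I=(\gamma_0,\dots,\gamma_l)\in\Lambda^{l+1}$, which is alternating in $I$ and satisfies $a_{\gamma I}=\gamma_*a_I$. Put
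$$\|a\|^2=V^{l+1}\sum_{\gamma_0=1}\|a_I\|^2,\qquad [a]^2=V^{l+1}\sum_{\gamma_0=1}[a_I]^2=V^{l+1}\sum_I\|a_I\|^2_{L^r(D)} .$$
Operators on forms act componentwise, and (5.1)–(5.4) hold for chains. Define $(\delta a)_I=\sum_\gamma a_{(\gamma,I)}$, so that $\delta^2=0$.

Call $a$ *$\lambda$-supported* if
$$\operatorname{supp}a_I\subset\bigcap_{\gamma\in I}\gamma\big(\{\psi\le-1/\lambda\}\cap A(1/\lambda)D\big)\quad\text{for all }I.$$
By Lemma 4.1(a), at most $C\lambda^{n+1}V$ indices $\gamma$ then contribute on $D$. The Cauchy–Schwarz inequality gives
$$\|\delta a\|\le C\lambda^n\|a\|,\qquad[\delta a]\le C\lambda^n[a]. \tag{5.5}$$
For $l=0$, the second inequality reads $\|\delta a\|_{L^r(D)}\le C\lambda^n[a]$.

### Step 2. Whitney forms

Fix a smooth $F:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. For $\varepsilon\le\tau\le\frac12$, put
$$F_\gamma=F(\psi_\gamma),\qquad f_\gamma=F_\gamma\,\gamma_*\zeta_\tau,\qquad G=\sum_\gamma f_\gamma .$$
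Since $f_1\ge\zeta_1$, we have $G\ge V$. For $I=(\gamma_0,\dots,\gamma_j)$ with $j\le q+1$, define
$$\sigma_I=\sum_{k=0}^j(-1)^kf_{\gamma_k}\bigwedge_{l\ne k}\bar\partial f_{\gamma_l},\qquad (w^\tau_j)_I=j!\,G^{-j-1}\sigma_I .$$
These are the Whitney forms of the partition of unity $f_\gamma/G$, because the terms containing $\bar\partial G$ cancel. The chain $w_j^\tau$ is $1/\tau$-supported, and
$$\delta w_0^\tau=1,\qquad\delta w^\tau_{j+1}=\bar\partial w_j^\tau .$$
Let $\tilde\sigma_I$ and $\tilde w_j^\tau$ be obtained by deleting every term in which a translate of $\zeta_\tau$ is differentiated. We claim that
$$\|w_j^\tau\|+\|\tilde w_j^\tau\|\le C\tau^{-C}, \tag{5.6}$$
$$[w_j^\tau-\tilde w_j^\tau]+[w_j^\tau-w_j^{\tau'}]\le Ce^{-c/\tau}\qquad(\varepsilon\le\tau'\le\tau), \tag{5.7}$$
$$[\bar\partial w_q^\tau]\le Ce^{-c/\tau}+o(1). \tag{5.8}$$

We have $i\partial F_\gamma\wedge\bar\partial F_\gamma\le C(\omega+i\partial\bar\partial e^{\psi_\gamma})$ and $0\le e^{\psi_\gamma}\le1$. By the Chern–Levine–Nirenberg inequality, all wedge products of the $\bar\partial F_\gamma$ are uniformly bounded in $L^2(D)$. Hence so are $\sigma_I$ and $\tilde\sigma_I$. At most $(C\tau^{-n-1}V)^{j+1}$ of them are nonzero on $D$. This proves (5.6).

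By Lemma 4.1(b), $\sigma_I-\tilde\sigma_I$ is supported in measure at most $Ce^{-c/\tau}$ in $D$. So (5.1) bounds the first term of (5.7).

Now replace $\tau$ by $\tau'\in[\tau/2,\tau]$. Each $\sigma_I$ and $f_\gamma$ again changes only on a set of measure at most $Ce^{-c/\tau}$ in $D$. Thus $G/V$ changes by at most $Ce^{-c/\tau}$ in $L^1(D)$, and the bounded function $(V/G)^{j+1}$ changes by at most $Ce^{-c/\tau}$ in $L^{2n}(D)$. Hölder's inequality bounds the second term of (5.7) for such $\tau'$. Summing over dyadic scales gives it for all $\tau'$.

Finally, $\mathcal C$ has rank $q$. By (2.2), any wedge product of $q+1$ of the forms $\partial F_\gamma$ tends to zero in measure on $D$, uniformly in the indices. Being bounded in $L^2(D)$, it tends to zero in $L^r(D)$. Hence $[\tilde w^\tau_{q+1}]=o(1)$, and (5.8) follows from (5.5) and (5.7).

### Step 3. Solving $\bar\partial$ with controlled support

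The following is a quantitative Runge-type argument.

**Claim.** Let $\lambda$ be large, let $\varepsilon\le\varepsilon_0(\lambda)$, and let $1\le j\le q$. Let $a$ be a $\lambda$-supported $j$-chain of $(0,j)$-forms with $\|a\|\le e^\lambda$. Then there is a $\lambda^4$-supported $j$-chain $g$ with
$$\|g\|\le Ce^{4\lambda},\qquad[a-\bar\partial g]\le C\|Ra\|+e^{-\lambda}.$$

*Proof.* For each $I$, put
$$\psi_I=\varepsilon\log\Big(\frac1{j+1}\sum_{\gamma\in I}e^{\psi_\gamma/\varepsilon}\Big),\qquad y=3\lambda^2\psi_I,\qquad \phi=\log(e^{-6\lambda}+e^{2y})+e^y .$$
Then $0\le\max_{\gamma\in I}\psi_\gamma-\psi_I\le C\varepsilon$ and $i\partial\bar\partial\psi_I\ge-\varepsilon\omega$. Consequently
$$-6\lambda\le\phi\le2,\qquad e^\phi\le Ce^{-6\lambda}\ \text{ on }\operatorname{supp}a_I,\qquad i\partial\bar\partial\phi\ge e^y\,i\partial y\wedge\bar\partial y-9\lambda^2\varepsilon\,\omega .$$

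Let $u_I$ be the solution of $\bar\partial u_I=a_I-Ra_I$ that minimizes $\int|u_I|^2e^\phi$. By (5.4), this minimum is at most $C\|a_I\|^2$. Hence $\|u\|\le Ce^{4\lambda}$. By minimality, the weighted adjoint of $\bar\partial$ kills $u_I$.

Apply the Bochner–Kodaira–Nakano inequality [De, Chapters VII–VIII] on the complete manifold $N$, for the trivial bundle with metric $e^\phi$. On a component $d\bar z_J$, the curvature term is the sum of the eigenvalues of $i\partial\bar\partial\phi$ with indices outside $J$. We obtain
$$\int e^{y+\phi}|\bar\partial y\wedge u_I|^2\le\int|a_I-Ra_I|^2e^\phi+C\lambda^2\varepsilon\|a_I\|^2\le C\|Ra_I\|^2+Ce^{-6\lambda}\|a_I\|^2 .$$

Fix a cutoff $\chi$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$, and put $u'_I=\chi(y)u_I$. Then
$$a_I-\bar\partial u'_I=\chi(y)Ra_I-\chi'(y)\,\bar\partial y\wedge u_I .$$
Since $e^{y+\phi}\ge c$ where $\chi'(y)\ne0$, we get $\|a-\bar\partial u'\|\le C\|Ra\|+Ce^{-2\lambda}$. On $\operatorname{supp}u_I'$ we have $\psi_\gamma\le-1/(4\lambda^2)$ for every $\gamma\in I$.

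Set $\zeta_I=\prod_{\gamma\in I}\gamma_*\zeta_{\lambda^{-4}}$ and $g_I=\zeta_Iu'_I$. Then
$$a_I-\bar\partial g_I=\zeta_I(a_I-\bar\partial u_I')+(1-\zeta_I)a_I-\bar\partial\zeta_I\wedge u'_I .$$
By Lemma 4.1(b), the last two terms are supported in measure at most $Ce^{-c\lambda^2}$ in each cell. By (5.1), they contribute at most $Ce^{4\lambda-c\lambda^2}$ to $[a-\bar\partial g]$.

The construction is linear in $a_I$, symmetric in $I$, and equivariant. So $g$ is a chain. ∎

### Step 4. The top Whitney form is not almost exact

Let $\lambda$ be large and write $w_j=w_j^{1/\lambda}$. We show that, for all sufficiently small $\varepsilon$,
$$\|Rw_q\|>e^{-\sqrt\lambda}. \tag{5.9}$$

Suppose not. Put $\lambda_j=\lambda^{4^{q-j}}$. By descending induction we construct $\lambda_j$-supported $j$-chains $a_j$ of $(0,j)$-forms with
$$\delta a_j=\delta w_j,\qquad\|a_j\|\le e^{\lambda_j},\qquad\|Ra_j\|\le\lambda^Ce^{-\sqrt\lambda}.$$
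Start with $a_q=w_q$. Given $a_j$ with $j\ge1$, take $g_j$ from Step 3 and put $a_{j-1}=w_{j-1}-\delta g_j$. The first two properties follow from $\delta^2=0$, (5.5) and (5.6). Moreover,
$$\bar\partial a_{j-1}=\delta w_j-\delta\bar\partial g_j=\delta(a_j-\bar\partial g_j).$$
So (5.3), (5.5) and Step 3 give the third property.

At the end we have $\delta a_0=1$ and $\|a_0\|=\|Ra_0\|\le\lambda^Ce^{-\sqrt\lambda}$. This contradicts (5.5) for large $\lambda$.

### Step 5. Mass near the bottom of the spectrum

Write $w=w_q$ and $\tilde w=\tilde w_q^{1/\lambda}$. For $0<\eta\le1$ and $\tau\le1/\lambda$, decompose
$$Rw=\Pi_\eta Rw+(\Pi_1-\Pi_\eta)Rw_q^\tau+(\Pi_1-\Pi_\eta)R(w-w_q^\tau)+(1-\Pi_1)Rw .$$
By (5.2) and (5.7)–(5.9),
$$e^{-\sqrt\lambda}\le\|\Pi_\eta\tilde w\|+Ce^{-c\lambda}+C\eta^{-1/2}e^{-c/\tau}+o(1).$$
Fix $\lambda$ large. Let $\varepsilon\to0$, and then $\tau\to0$. For every $\eta>0$ we find
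$$\liminf_{\varepsilon\to0}\|\Pi_\eta\tilde w\|\ge\tfrac12e^{-\sqrt\lambda}.$$

### Step 6. Passing to the limit

Constants may now depend on the fixed $\lambda$. Choose a sequence along which $\varepsilon,\eta\to0$ and $v=\Pi_\eta\tilde w$ satisfies $c\le\|v\|\le C$. Let $\mu$ be $V^{-q-1}$ times counting measure on $\Lambda^{q+1}$, and put $h_I=V^{q+1}\bar v_I$. By (2.1), the limit construction applies to the $\ell^2(\mu)$-valued forms $(h_I)_I$. It gives a closed holomorphic $q$-form $\beta$ with values in a tempered representation $\mathfrak H$. We now extract a transverse form from $\beta$.

The equality $\langle v,\tilde w\rangle=\|v\|^2$, estimate (2.1), and Lemma 2.1(a) give
$$\int\!\Big(\int_D|h_I||\tilde\sigma_I|\Big)d\mu\ge c,\qquad\int\|h_I\|^2_{C^1(D')}\,d\mu\le C,\qquad\int e_I\,d\mu\to0,$$
where
$$e_I=\|dh_I\|^2_{L^2(D')}+\sum_{\gamma\in I}\|\partial F_\gamma\wedge h_I\|^2_{L^2(D)} .$$
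Recall that $\|\tilde\sigma_I\|_{L^2(D)}\le C$, and that $\tilde\sigma_I|_D=0$ outside a set of indices of bounded $\mu$-measure. By the Cauchy–Schwarz and Chebyshev inequalities, there are sets $J$ with $\mu(J)\ge c$ on which, uniformly,
$$\int_D|h_I||\tilde\sigma_I|\ge c,\qquad\|h_I\|_{C^1(D')}\le C,\qquad e_I\to0 .$$

Take any sequence of indices $I\in J$. Along a subsequence, $h_I$ converges uniformly on $D$ to a holomorphic form $h$. Since $\|\tilde\sigma_I\|_{L^1(D)}\ge c$ and $\|\tilde\sigma_I\|_{L^2(D)}\le C$, we have $|\tilde\sigma_I|\ge c$ on a subset of $D$ of measure at least $c$. After shrinking this subset, and using (2.2), we also have on it
$$|\partial F_\gamma|\le C,\qquad\operatorname{dist}(\partial F_\gamma,\mathcal C)=o(1),\qquad|\partial F_\gamma\wedge h_I|=o(1)\qquad(\gamma\in I).$$

The points over $X^\circ$ that lie in infinitely many of these subsets form a set of positive measure. At such a point $x$, some $q$ of the covectors $\partial F_\gamma$ subconverge to a basis of $\mathcal C_x$. Each member of this basis has zero wedge product with $h(x)$, so $h(x)\in\bigwedge^q\mathcal C_x$. By analyticity, this holds at every point of $D$ over $X^\circ$. Therefore, at each such point, the image of $h_I$ in $\Omega^q/\bigwedge^q\mathcal C$ tends to zero uniformly for $I\in J$.

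Let $P$ be the projection of $\mathfrak H$ defined by the sets $J$. Let $\beta^\perp$ be the image of $\beta$ in $(\Omega^q/\bigwedge^q\mathcal C)\otimes\mathfrak H$ over $X^\circ$. We have shown that $P\beta^\perp=0$ on $D$, hence everywhere by analyticity. On the other hand $P\beta\ne0$, because $\|h_I\|_{L^2(D)}\ge c$ on $J$.

The coefficients of $\beta^\perp$ span a closed invariant subspace $\mathfrak H'\subset\ker P$. The projection of $\beta$ to $(\mathfrak H')^\perp$ is therefore nonzero, and it is a transverse form. This proves Proposition 5.1. ∎

## 6. From a transverse form to a fibration

A group is *just infinite* if it is infinite and all its proper quotients are finite. The use of free subgroups below follows an idea of Carrière and Ghys; see [BG].

**Proposition 6.1.** Suppose that $\Lambda$ is just infinite and not virtually solvable. Suppose also that $N$ carries a transverse form with nonconstant Gauss map $\Phi$. Then there is a nonconstant rational function $f$ on $X$ with $df\wedge\mathcal H=0$.

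*Proof.* The scalar components of the form generate a rank-one sheaf whose saturation is a line bundle. So near every point of $N$ the form equals $\xi\otimes b$ with $b$ holomorphic. The currents $i\partial\bar\partial\log\|b\|^2$ define a closed positive current $\Theta$ on $X$.

Shrink $X^\circ$ so that, on its preimage $N^\circ$, we have $b\neq0$ and $d\Phi$ has constant rank $k$. Then $1\le k<n$. The form $\Theta|_{X^\circ}$ is smooth, and its mass $\int_{X^\circ}\Theta^k\wedge\omega^{n-k}$ is finite [BEGZ, §1].

Let $Z$ be the space of germs of $k$-dimensional submanifolds of $\mathbb P(\mathfrak H)$ that occur as local images of $\Phi|_{N^\circ}$. It is a connected complex manifold, and it is Hausdorff by the identity theorem. The map $N^\circ\to Z$ is an equivariant surjective submersion. The Fubini–Study metric makes $Z$ a Riemannian manifold on which $\Lambda$ acts by isometries. Let $L$ be the closure of the image of $\Lambda$ in $\operatorname{Isom}(Z)$. By the Myers–Steenrod theorem, $L$ is a Lie group acting properly.

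We claim that $L$ is discrete. Otherwise $\Lambda$ has infinite image, so it acts faithfully. The normal subgroup $\Lambda\cap L^0$ is dense in $L^0\ne1$, so it has finite index in $\Lambda$. Hence it is finitely generated, and $L^0$ is not solvable.

Breuillard and Gelander [BG] proved that a finitely generated dense subgroup of a connected nonsolvable Lie group contains a dense free subgroup. Thus $\Lambda$ contains pairs $\gamma_1,\gamma_2$, arbitrarily close to $1$ in $L$, that generate a free group of rank two.

Let $b$ be a unit vector representing a value of $\Phi$. Then $b\otimes\bar b$ is almost fixed by $\gamma_1$ and $\gamma_2$. But $\mathfrak H\otimes\bar{\mathfrak H}$ is tempered, so by Kesten's theorem [Ke] the operator $\gamma_1+\gamma_1^{-1}+\gamma_2+\gamma_2^{-1}$ has norm at most $2\sqrt3<4$ on it. This contradiction proves the claim.

We obtain a holomorphic map $X^\circ\to Z/L$. By Fubini's theorem and the finiteness of the mass above, almost every fibre has finite volume. By Bishop's theorem [Bi], the closure of such a fibre is a subvariety of $X$.

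So the algebraic leaves of the algebraic foliation $\ker d\Phi$ fill a set of positive measure. Since the Chow variety has countably many components, this foliation is given by the fibres of a rational map. As $\mathcal F\subset\ker d\Phi$, any nonconstant rational function on the base gives the required $f$. ∎

## 7. Proof of Theorem A

We argue by induction on $p$. A generically large cover of a positive-dimensional variety has infinite volume, so $\mathcal H^0(M)=0$. Let $p\ge1$, and suppose that $\mathcal H^p(M)\ne0$.

**There are no first integrals.** On a generically large cover of a smooth projective $n$-fold, no nonzero $\alpha\in\mathcal H^p$ satisfies $df\wedge\alpha=0$ for a nonconstant rational function $f$.

To see this, blow up so that $f$ becomes a morphism to $\mathbb P^1$. The pulled-back cover is generically large, and $\alpha$ remains $L^2$ by (2.1). Along a general fibre, $\alpha=df\wedge\alpha'$ defines a nonzero holomorphic $(p-1)$-form $\alpha'$ on the preimage of that fibre. It is $L^2$ by (2.1). By Fubini's theorem, for almost every fibre the components of this preimage are generically large covers. This contradicts the induction hypothesis, since $p-1\le2$ and $p-1<n-1$.

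**Choice of a quotient.** Apply Lemma 3.2 to the finite covers of $X$ dominated by $M$. It shows that no finite-index subgroup of $\Gamma$ surjects onto $\mathbb Z$. Hence $\Gamma$ has no infinite virtually solvable quotient.

Every infinite finitely generated group has a just infinite quotient. Let $\Lambda$ be one for $\Gamma$, and let $N$ be the corresponding cover. By Proposition 6.1, it suffices to find a transverse form on $N$ with nonconstant Gauss map. By Lemma 3.1, we have $q\le p-1\le2$.

We use the following observation. Let $\beta\ne0$ be an equivariant closed holomorphic section of $\mathcal C\otimes\mathfrak H$, with $\mathfrak H$ tempered, and let $k$ be its generic rank. Then $\beta^{\wedge k}$ is a transverse form with values in $\mathfrak H^{\otimes k}$. If its Gauss map is constant, the coefficients of $\beta$ span a finite-dimensional space.

**Case 1: $\Lambda$ is amenable.** By Brooks' theorem [Br], $\Lambda$ is amenable exactly when $0$ is in the spectrum on functions. Here $0$ is not an eigenvalue. So there are real functions $g_k=\Pi_{\eta_k}g_k$ with $\|\partial g_k\|=1$ and $\eta_k\to0$.

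Apply the limit construction to $\partial g_k$, obtaining $\beta\ne0$. The form $\beta+\bar\beta$ has zero periods. Hence $\beta=\partial g$, where $g$ is a pluriharmonic map to a real Hilbert space. It has bounded differential and is equivariant for an affine isometric action. By Lemma 2.1(b) on $M$, the form $\beta$ is a section of $\mathcal C\otimes\mathfrak H$.

Suppose that the resulting Gauss map is constant. Then $g$ takes values in a finite-dimensional invariant affine subspace. The group $\Lambda$ acts on this subspace through an infinite quotient, since otherwise $g$ would descend to a compact manifold and be constant. By the Tits alternative, this amenable linear quotient is virtually solvable, which is impossible. So the Gauss map is nonconstant.

**Case 2: $\Lambda$ is not amenable.** A tempered representation then has no invariant line, so every transverse form has nonconstant Gauss map. By Brooks' theorem, $0$ is not in the spectrum on functions.

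Proposition 5.1 therefore gives a transverse form if $q\le1$. It also gives one if $q=2$ and $0$ is not in the spectrum on $(0,1)$-forms.

In the remaining case, $q=2$ and $0$ is in the spectrum on $(1,0)$-forms. Then $p=3$, so $M$ is simply connected. The limit construction gives a nonzero closed holomorphic $1$-form $\beta$ with tempered coefficients. Its scalar components are bounded, and they are exact on $M$. By Lemma 2.1(b), $\beta$ is a section of $\mathcal C\otimes\mathfrak H$. The observation above again gives a transverse form.

In all cases Proposition 6.1 produces a first integral, a contradiction. ∎

**Remark.** The argument stops at $p=3$ for the following reason. If $q\ge3$, the spectral hypothesis of Proposition 5.1 could fail in a degree $j$ with $2\le j<q$. I do not know how to obtain a transverse form in that situation.
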